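\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
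\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[A fourth moment bound for periods over surfaces]{A fourth moment bound for the periods of Hecke-Maass forms on arithmetic hyperbolic 3-manifolds over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact congruence arithmetic hyperbolic 3-manifold and let $Y\subset X$ be a totally geodesic surface, closed or not. We show that the smoothly truncated period over $Y$ of a Hecke-Maass form with spectral parameter $\lambda$ is $O(\lambda^{-1/4+\eps})$. The previous exponent, due to Hou, was $1/74$. The bound follows from an estimate for the fourth moment of the periods in a spectral window of bounded length, which is optimal up to the factor $\lambda^\eps$.
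\end{abstract}
\maketitle

\section{Introduction}

Consider a compact Riemannian manifold $X$, a hypersurface $Y\subset X$ with clean self-intersections, and a weight $b\in C_c^\infty(Y)$. The period of an $L^2$-normalized Laplace eigenfunction $\psi$ is
\[
P_Y(\psi,b)=\int_Y b(x)\psi(x)\,dx.
\]
For an orthonormal basis of eigenfunctions $\psi_j$ with frequencies $\lambda_j$, the Kuznecov formula of Zelditch \cite{Ze} reads
\begin{equation}\label{kuznecov}
\sum_{\lambda_j\le\lambda}|P_Y(\psi_j,b)|^2=C\lambda+O(1),
\end{equation}
with $C>0$ when $b\ne0$. It contains the local bound $P_Y(\psi,b)\ll1$, which is attained on the round sphere. For totally geodesic $Y$ in negative curvature, Sogge, Xi and Zhang \cite{SXZ} and Wyman \cite{Wy} gained a factor $(\log\lambda)^{-1/2}$.

From now on $X$ is a compact congruence arithmetic hyperbolic 3-manifold, attached to a quaternion division algebra $B$ over a number field $E$ with one complex place. We take $\psi$ to be an $L^2$-normalized Hecke-Maass form and write $1+\lambda^2$ for its Laplace eigenvalue. Hou \cite{Hou} proved the power saving
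\[
P_Y(\psi,b)\ll_\eps\lambda^{-1/74+\eps}
\]
for every totally geodesic surface $Y$, when $E$ is a quadratic extension of a totally real field and $B$ is defined over that field. Our main result improves the exponent and needs no such assumption on $E$ and $B$.

\begin{theorem}\label{main}
Let $\psi$ be a Hecke-Maass form on $X$ with spectral parameter $\lambda\ge1$, let $Y\subset X$ be a totally geodesic surface, and let $b\in C_c^\infty(Y)$. Then
\[
P_Y(\psi,b)\ll_\eps\lambda^{-1/4+\eps}.
\]
The implied constant is uniform in $Y$. It depends only on $X$, $\eps$, the diameter in $Y$ of the support of $b$, and bounds for $b$ and finitely many of its derivatives.
\end{theorem}

Theorem \ref{main} is obtained by keeping one term in the following estimate.

\begin{theorem}\label{fourth}
Let $\{\psi_j\}$ be an orthonormal family of Hecke-Maass forms on $X$ with spectral parameters $\lambda_j$. With $Y$, $b$ and the implied constant as in Theorem \ref{main}, we have for $\lambda\ge1$
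\[
\sum_{|\lambda_j-\lambda|\le1}|P_Y(\psi_j,b)|^4\ll_\eps\lambda^{-1+\eps}.
\]
\end{theorem}

The exponent $-1$ cannot be lowered. This is a consequence of distinction, by the mechanism found by Rudnick and Sarnak \cite{RS} and discussed for these periods in \cite[\S1]{Hou}.

\begin{proposition}\label{sharp}
Suppose that $E$ is imaginary quadratic and $B=D\otimes_\BQ E$, where $D$ is an indefinite quaternion algebra over $\BQ$. Let $Y$ be the closed surface defined by $D$, and let $\{\psi_j\}$ be an orthonormal basis of Hecke-Maass forms. There is a constant $A$ such that, for all large $\lambda$,
\[
\sum_{|\lambda_j-\lambda|\le A}|P_Y(\psi_j,1)|^4\gg\lambda^{-1}
\qquad\text{and}\qquad
\max_{|\lambda_j-\lambda|\le A}|P_Y(\psi_j,1)|\gg\lambda^{-1/2}.
\]
\end{proposition}

The best bound that one can hope for in Theorem \ref{main} is therefore $\lambda^{-1/2+\eps}$. For closed $Y$ this is the bound predicted by period formulas and estimates for $L$-functions, see \cite[\S1]{Hou}. We do not reach it. Proposition \ref{sharp} shows that $1/4$ is the largest exponent that follows from a uniform bound for the fourth moment alone.

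\medskip

Hou's proof uses the amplification method of Iwaniec and Sarnak \cite{IS}, as adapted to restriction problems by Marshall \cite{Mar}; see also \cite{Hou2}. We use no amplifier. Instead we double the moment by means of the pole of the Rankin-Selberg $L$-function. For sup-norms this idea was used by Steiner \cite{St}, and it was developed through the theta correspondence by Khayutin, Nelson and Steiner \cite{KS,KNS,St3}. See also Assing and Humphries \cite{AH} on spectral fourth moments of Maass forms.

The resulting exponential sums are treated with tools from the study of values of quadratic forms. We bound theta sums by heights of lattices, as in the work of Buterus, G\"otze, Hille and Margulis \cite{BGHM}, and we average these heights by the method of Eskin, Margulis and Mozes \cite{EMM}. Lemma \ref{two points} is a relative of the multiplicative inequality of Bentkus and G\"otze \cite{BG}. The main point of our argument is to couple the averaging of heights with the energy inequality for a wave equation.

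\subsection{Outline of the proof}
We insert the Hecke operator $T(\fn)$ into the pretrace formula and integrate over $Y\times Y$. The spectral side is, roughly,
\[
S(\fn)=\sum_{|\lambda_j-\lambda|\le1}a_j(\fn)|P_Y(\psi_j,b)|^2,
\]
where $a_j(\fn)$ are the Hecke eigenvalues. Let $R$ be a large power of $\lambda$. By Rankin-Selberg theory, the mean of $|S(\fn)|^2$ over ideals of norm about $R^2$ controls the fourth moment (Proposition \ref{mean value}). The geometric side is a sum $\Sigma(n)$ of $e^{i\lambda\ell(x)}$ over quaternions $x$ of reduced norm $n$, where $\ell(x)$ is the distance between the planes $\BH^2$ and $x\BH^2$. In Section \ref{sec moment} we deduce Theorem \ref{fourth} from a mean square bound for $\Sigma(n)$, namely Proposition \ref{exp sum}.

This bound is proved in Section \ref{sec sum}. By duality and Fourier analysis we reduce it to an estimate for $\int|V\Theta|$. Here $\Theta$ is a quadratic exponential sum, and $V$ solves a wave equation in $2+1$ dimensions. The typical size of $\Theta$ is acceptable, but $\Theta$ can have peaks too high for a direct use of the Cauchy-Schwarz inequality. We therefore compare $V$ and $\Theta$ one scale at a time. The sum $|\Theta|^2$ is bounded by the height of a lattice. On passing to the next scale, this height is controlled in a mixed space-time norm (Proposition \ref{one step}). Finite speed of propagation controls the local energy of $V$ in the dual norm (Lemma \ref{energy step}). Iteration takes us to a scale at which the height can be computed from a rational approximation.

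Proposition \ref{sharp} is proved in Section \ref{sec lower}.

\section{Notation}\label{sec notation}

We use $\ll$, $\asymp$ and $O(\cdot)$ in the usual way, and put $e(t)=e^{2\pi it}$. Unless stated otherwise, implied constants may depend on the data listed in Theorem \ref{main}. We may assume that $\lambda$ is large and $\eps$ is small. A quantity is \emph{negligible} if it is $O_A(\lambda^{-A})$ for every $A$.

\subsection{Quaternion algebras}
Let $E$ be a number field of degree $d$ with exactly one complex place, ring of integers $\cO$ and finite adeles $\BA_f$. Let $B$ be a quaternion division algebra over $E$ that is ramified at all real places. We denote by $\iota$, $\trd$ and $\nrd$ its standard involution, reduced trace and reduced norm, by $B^1$ its group of norm one elements, and by $\cO_B$ a maximal order. Write
\[
E_\infty=E\otimes\BR=\BC\times\BR^{d-2},\qquad B_\infty=B\otimes\BR=M_2(\BC)\times B',
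\]
where $B'$ is a product of copies of Hamilton's quaternions. Elements of these algebras are written $\alpha=(\alpha_0,\alpha')$ and $x=(x_0,x')$. We fix a Euclidean norm on $B'$ and use the Frobenius norm on $M_2(\BC)$. For $y\in M_2(\BC)$, $\bar y$ is the entrywise complex conjugate. With $\Tr$ the trace of $E_\infty/\BR$, the pairing $\langle x,y\rangle=\Tr\trd(x\iota(y))$ on $B_\infty$ is nondegenerate.

\subsection{Arithmetic manifolds and Hecke-Maass forms}
Let $\BH^3=\SL(2,\BC)/\SU(2)$ and $\BH^2=\SL(2,\BR)/\SO(2)$. Let $K$ be an open subgroup of $\widehat\cO_B^1$ and put $\Gamma=B^1\cap K$. By strong approximation,
\[
X=\Gamma\backslash\BH^3=B^1\backslash\big(\BH^3\times B^1(\BA_f)/K\big).
\]
Fix an integer $q_0\ge3$, divisible by the primes at which $B$ ramifies, such that $K$ contains the principal congruence subgroup of level $q_0$. For a finite place $v\nmid q_0$, let $T_v$ be the Hecke operator given by the double coset of $\operatorname{diag}(\varpi_v,\varpi_v^{-1})$ in $\SL(2,E_v)$. A \emph{Hecke-Maass form} is a joint eigenfunction of the Laplacian and the $T_v$.

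After a partition of unity, the period takes the form
\[
P(\psi)=\int_{\BH^2}b(z)\psi(g_0z)\,dz,
\]
with $b\in C_c^\infty(\BH^2)$ supported in a fixed ball and $g_0$ in a fixed compact subset of $\SL(2,\BC)$. We conjugate the embedding $B\to M_2(\BC)$ by $g_0$, and so assume that $g_0=1$. The lattice $\cO_B\subset B_\infty$ then varies in a compact family, on which all our estimates are uniform.

For $x=(x_{ij})\in M_2(\BC)$ put
\[
Q(x)=\tfrac12\trd(x\iota(\bar x))=\Re(x_{11}\bar x_{22}-x_{12}\bar x_{21}).
\]
Realize $\BH^3$ in the space of Hermitian matrices with the Lorentz form $-\det$, on which $x\in\GL(2,\BC)$ acts by $H\mapsto xHx^*/|\det x|$. The plane $\BH^2$ has unit normal $\left(\begin{smallmatrix}0&i\\-i&0\end{smallmatrix}\right)$, and the inner product of this vector with its image under $x$ is $Q(x)/|\det x|$. Hence $\BH^2$ and $x\BH^2$ are at positive distance exactly when $|Q(x)|>|\det x|$. The distance $\ell(x)$ is then given by
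\begin{equation}\label{ell}
\cosh\ell(x)=|Q(x)|/|\det x|.
\end{equation}

\subsection{Automorphic representations}\label{sec reps}
We need the Hecke operators of $B^\times$. By Chevalley's theorem \cite{Ch}, every subgroup of finite index in $\cO^\times$ is a congruence subgroup. So there is a multiple $q$ of $q_0$ such that every element of
\[
U=\{u\in\cO^\times:u\equiv1\bmod q\}
\]
is the square of a unit congruent to $1$ modulo $q_0$. Let $\widetilde K\subset\widehat\cO_B^\times$ be the principal congruence subgroup of level $q$, and put
\[
\widetilde X=B^\times\backslash\big(\BH^3\times B^\times(\BA_f)/\widetilde K\big).
\]
Our choice of $q$ gives $B^\times\cap\widetilde K\subset E^\times\Gamma$, so the identity component of $\widetilde X$ is a finite cover of $X$. For a function $\phi$ on $\widetilde X$ we define $P(\phi)$ using this component.

We have $L^2(\widetilde X)=\bigoplus_\pi L^2(\widetilde X)_\pi$, where $\pi$ runs over automorphic representations of $B^\times$, each of multiplicity one. Let $\lambda_\pi$ be the spectral parameter of $\pi$, and put
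\[
\cP(\pi)=\sum_\phi|P(\phi)|^2,
\]
where $\phi$ runs over an orthonormal basis of $L^2(\widetilde X)_\pi$. We identify an infinite-dimensional $\pi$ with its Jacquet-Langlands transfer to $\GL(2)$. This is cuspidal, unramified outside $q$, of bounded conductor, and of weight two at the real places. Its central character $\omega_\pi$ is trivial at infinity and lies in a fixed finite set.

For an ideal $\fn$ prime to $q$, let $T(\fn)$ be $(\Nm\fn)^{-1/2}$ times the Hecke operator given by the set of $g\in\widehat\cO_B$ such that $g\equiv1\bmod q$ and $\nrd g$ generates $\fn$. It acts on $L^2(\widetilde X)_\pi$ by the Dirichlet coefficient $a_\pi(\fn)$ of $L(s,\pi)$.

Call two infinite-dimensional representations in $L^2(\widetilde X)$ \emph{equivalent} if their adjoint lifts agree at all $v\nmid q$. A theorem of Ramakrishnan \cite[Theorem 4.1.2]{Ra} states that cuspidal representations $\pi,\pi'$ of $\GL(2)$ whose adjoint lifts agree almost everywhere satisfy $\pi'\simeq\pi\otimes\chi$ for a Hecke character $\chi$. In our case $\chi$ is unramified outside $q$ and $\chi^2=\omega_{\pi'}/\omega_\pi$, so $\chi$ lies in a fixed finite set. Thus every equivalence class has $O(1)$ members.

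\begin{lemma}\label{transfer}
For an orthonormal family $\{\psi_j\}$ of Hecke-Maass forms on $X$,
\[
\sum_{|\lambda_j-\lambda|\le1}|P(\psi_j)|^4\ll\sum_{|\lambda_\pi-\lambda|\le1}\cP(\pi)^2.
\]
\end{lemma}

\begin{proof}
Pull $\psi_j$ back to the identity component of $\widetilde X$ and extend it by zero. This operation is a fixed multiple of an isometry and preserves $P$. For $v\nmid q$, the double coset of $\operatorname{diag}(\varpi_v,\varpi_v^{-1})$ in $\GL(2,E_v)$ has the same coset representatives as $T_v$. By strong approximation its Hecke operator preserves the components of $\widetilde X$, and the extended function is an eigenfunction of it. The eigenvalue of this operator on $\pi$ determines $\Ad\pi_v$. So each $\psi_j$ lies in the sum of the $L^2(\widetilde X)_\pi$ over one equivalence class. By Bessel's inequality, the sum of $|P(\psi_j)|^2$ over the $\psi_j$ belonging to a class is $\ll\sum\cP(\pi)$, where $\pi$ runs over the members of the class in the window. Now square and sum over the classes.
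\end{proof}

\subsection{Heights of lattices}
For a lattice $\Lambda$ in a Euclidean space $W$, define
\[
\hgt(\Lambda)=\max_{L\subset\Lambda}\covol(L)^{-1}.
\]
Here $L$ runs over all subgroups, $\covol(L)$ is the covolume of $L$ in its real span, and $\covol(0)=1$. If $\mu_i$ are the successive minima, then $\hgt(\Lambda)\asymp\prod(1+\mu_i^{-1})$ by Minkowski's second theorem. The ball of radius $t$ contains $\asymp\prod(1+t/\mu_i)$ points of $\Lambda$. Therefore
\begin{equation}\label{count}
\min(1,t)^{\dim W}\hgt(\Lambda)\ll\#\{\xi\in\Lambda:|\xi|\le t\}\ll\max(1,t)^{\dim W}\hgt(\Lambda).
\end{equation}

\section{The fourth moment}\label{sec moment}

In this section we bound the fourth moment by a mean square of geometric sums. We then deduce the main theorems from the estimate for these sums that is proved in Sections \ref{sec height} and \ref{sec sum}.

\subsection{A mean value inequality}
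Fix a nonzero function $\kappa\in C_c^\infty((1,2))$ with $\kappa\ge0$, and let $k_\lambda(r)=\lambda e^{i\lambda r}\kappa(r)$. As a radial function on $\BH^3$ it has Harish-Chandra transform
\[
h_\lambda(t)=4\pi\lambda\int e^{i\lambda r}\kappa(r)\sinh r\,\frac{\sin tr}{t}\,dr.
\]
We have $h_\lambda(t)\ll1$ on $[\lambda/2,2\lambda]$, and $|h_\lambda(t)|\gg1$ for $|t-\lambda|\le1$. For all other $t\in[0,\infty)\cup i[0,1]$, integration by parts gives $h_\lambda(t)\ll_A(\lambda+|t|)^{-A}$. We shall not need $h_\lambda$ to be positive, which is why $k_\lambda$ can be supported away from the origin.

For $x\in\GL(2,\BC)$ put
\[
I(\lambda,x)=\iint_{\BH^2\times\BH^2}b(z_1)\overline{b(z_2)}\,k_\lambda(\dist(z_1,xz_2))\,dz_1dz_2,
\]
and let $\cL=q\cO_B$. We integrate the pretrace formula on $\widetilde X$ for $k_\lambda$ and $T(\fn)$ against $b\times\bar b$. This gives
\begin{equation}\label{pretrace}
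S(\fn):=\sum_\pi h_\lambda(\lambda_\pi)\cP(\pi)a_\pi(\fn)
=(\Nm\fn)^{-1/2}\sum_{\substack{x\in(1+\cL)/U\\(\nrd x)=\fn}}I(\lambda,x_0).
\end{equation}

\begin{proposition}\label{mean value}
There is a constant $C\ge3$, depending only on $E$, such that for $R=\lambda^C$
\[
\sum_{|\lambda_\pi-\lambda|\le1}\cP(\pi)^2\ll\lambda^\eps R^{-2}\sum_{\substack{R^2\le\Nm\fn\le2R^2\\(\fn,q)=1}}|S(\fn)|^2+\lambda^{-1}.
\]
\end{proposition}

\begin{proof}
The local Weyl law gives $\sum_{|\lambda_\pi|\le t}\cP(\pi)\ll t^3$ for $t\ge1$, and trivially $a_\pi(\fn)\ll\Nm\fn$. So $S(\fn)$ differs negligibly from the subsum $S_0(\fn)$ over $\lambda/2\le\lambda_\pi\le2\lambda$. For $\pi,\pi'$ in this range,
\[
\sum_{(\fn,q)=1}\frac{a_\pi(\fn)\overline{a_{\pi'}(\fn)}}{(\Nm\fn)^s}
=\frac{L^q(s,\pi\times\widetilde\pi')}{L^q(2s,\omega_\pi\overline{\omega_{\pi'}})},
\]
where the superscript removes the Euler factors at $q$.

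We use two standard facts about this function. First, it is holomorphic in $\Re s\ge3/4$, apart from a simple pole at $s=1$ when $\pi=\pi'$. Away from the pole it is $\ll(\lambda|s|)^{C_0}$ by convexity, with $C_0$ depending only on $E$; see \cite[\S3]{HT}. Second, the residue $\rho_\pi$ satisfies $\rho_\pi\gg\lambda^{-\eps}$. This is the theorem of Hoffstein and Lockhart \cite{HL}, which holds over number fields by \cite{HR,Ba}; see also \cite[Lemma 3]{BH} and \cite{Mag}. The removed Euler factors are $\asymp1$ at $s=1$, by the known bounds towards the Ramanujan conjecture.

Let $\Phi\in C_c^\infty((1,2))$ be nonnegative with integral $1$. Mellin inversion and a contour shift to $\Re s=3/4$ give
\[
R^{-2}\sum_{(\fn,q)=1}\Phi\Big(\frac{\Nm\fn}{R^2}\Big)|S_0(\fn)|^2
=\sum_{\lambda/2\le\lambda_\pi\le2\lambda}\rho_\pi|h_\lambda(\lambda_\pi)|^2\cP(\pi)^2+O(R^{-1/2}\lambda^{C_0+6}).
\]
The terms on the right are nonnegative, and the claim follows with $C=2C_0+16$.
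\end{proof}

\subsection{Bounds for periods}
We keep $R=\lambda^C$ for the rest of the paper. The integral in \eqref{pretrace} has the following asymptotic form.

\begin{lemma}\label{stationary}
The function $I(\lambda,\cdot)$ is supported in a fixed compact subset of $\PGL(2,\BC)$. For every $A$,
\[
I(\lambda,x)=\lambda^{-1}e^{i\lambda\ell(x)}\cA_\lambda(x)+O_A(\lambda^{-A}),
\]
where $\cA_\lambda$ is smooth on $\PGL(2,\BC)$, is supported in a fixed compact subset of $\{1\le\ell\le2\}$, and has all derivatives bounded independently of $\lambda$.
\end{lemma}

\begin{proof}
The first statement is clear. On the support of the integrand, the phase $\dist(z_1,xz_2)$ is smooth. It is stationary exactly when the segment from $z_1$ to $xz_2$ is perpendicular to both planes. So there is at most one critical point, it depends smoothly on $x$, and the critical value is $\ell(x)$. Take normal coordinates $u_1,u_2\in\BR^2$ at the two feet of the perpendicular, related by parallel transport. In these coordinates the phase is
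\[
\ell+\frac{(|u_1|^2+|u_2|^2)\cosh\ell-2u_1\cdot u_2}{2\sinh\ell}+O(|u_1|^3+|u_2|^3).
\]
The Hessian is positive definite. The lemma follows from stationary phase with parameters \cite[Theorems 7.7.1 and 7.7.6]{Ho} in four variables.
\end{proof}

For a function $w$ on $B_\infty$ we write $w_R(x)=w(R^{-1/2}x_0,x')$.

\begin{proposition}\label{exp sum}
Fix a compact set $\cC\subset\{x\in B_\infty:|Q(x_0)|>|\det x_0|>0\}$. Let $w$ be a smooth function supported in $\cC$, with all derivatives bounded independently of $\lambda$. For $n\in\cO$ put
\[
\Sigma(n)=\sum_{\substack{x\in1+\cL\\\nrd x=n}}w_R(x)e^{i\lambda\ell(x_0)}.
\]
Then $\sum_n|\Sigma(n)|^2\ll\lambda^{1+\eps}R^4$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{fourth}]
Choose a set $\cN$ of representatives, modulo $U^2$, for the $n\in\cO$ with $R^2\le|\Nm n|\le2R^2$. By Dirichlet's unit theorem we may arrange that $|n_v|\asymp1$ at all real places $v$, and then $|n_0|\asymp R$. Each ideal has $O(1)$ generators in $\cN$. Since $-1\notin U$, each $U$-orbit in \eqref{pretrace} has exactly one member $x$ with $\nrd x\in\cN$. This member has $|x'|\ll1$, because $B'$ is definite. It has $|x_0|\ll R^{1/2}$ if $I(\lambda,x_0)\ne0$. There are $O(R^4)$ such $x$ in total.

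Let $w(x)$ be $\cA_\lambda(x_0)$ times a fixed smooth cutoff in $(|\det x_0|,x')\in(0,\infty)\times B'$, which equals $1$ at the points $(R^{-1/2}x_0,x')$ just described. For $A$ large, Lemma \ref{stationary} and Proposition \ref{exp sum} give
\[
\sum_{\fn}|S(\fn)|^2\ll R^{-2}\lambda^{-2}\sum_{n\in\cN}|\Sigma(n)|^2+1\ll\lambda^{-1+\eps}R^2,
\]
where $\fn$ runs over the ideals in Proposition \ref{mean value}. That proposition and Lemma \ref{transfer} now prove Theorem \ref{fourth}. Theorem \ref{main} is the case of a family with one member.
\end{proof}

\section{Estimates of heights}\label{sec height}

In this section implied constants depend only on $d$. For $s=(\tau,\beta)\in\BR\times\BC=\BR^3$, consider the real linear map
\[
M_sy=\beta y+\tau\bar y,\qquad y\in M_2(\BC).
\]
Its singular values are $|\tau|+|\beta|$ and $\big||\tau|-|\beta|\big|$, each with multiplicity four. Let $W=B_\infty\oplus B_\infty$, which has dimension $8d$. For $\rho>0$ define $g(s,\rho)\in\GL(W)$ by
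\[
g(s,\rho)(y_0,y';z_0,z')=\big(\rho^{1/2}y_0,\,y';\ \rho^{-1/2}(z_0+M_sy_0),\,z'\big).
\]
These maps satisfy
\begin{equation}\label{compose}
g(s',\rho')g(s,\rho)=g(s+\rho s',\rho\rho').
\end{equation}
The map $g(0,\rho)$ expands eight coordinates and contracts eight. So on the exterior algebra $\bigwedge W$ we have
\begin{equation}\label{norm}
\|g(s,\rho)^{\pm1}\|\ll\max(\rho,\rho^{-1})^4\qquad(|s|\ll1).
\end{equation}
In particular, for any lattice $\Lambda\subset W$,
\begin{equation}\label{lipschitz}
\hgt(g(s,r)\Lambda)\ll\max(r/r',r'/r)^4\hgt(g(s',r')\Lambda)\qquad(|s-s'|\ll r').
\end{equation}

\subsection{A single vector}
Fix a unit vector $\omega\in\bigwedge^jW$ and put $F(s,\rho)=\|g(s,\rho)\omega\|^{-1}$.

\begin{lemma}\label{two points}
If $\delta=|s-s'|\ge\rho$, then
\[
F(s,\rho)F(s',\rho)\ll(\delta/\rho)^4F(s,\delta)^2.
\]
If $s$ and $s'$ have the same $\tau$-coordinate, the factor $(\delta/\rho)^4$ may be omitted.
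\end{lemma}

\begin{proof}
We use \eqref{compose} and replace $\omega$ by $g(s,\delta)\omega$. It then suffices to show that
\[
\|g(0,\rho)\omega\|\,\|g(s,\rho)\omega\|\gg\rho^4\|\omega\|^2\qquad(|s|=1,\ \rho\le1),
\]
and that $\rho^4$ may be omitted when $\tau=0$.

Choose orthonormal coordinates $y_0=(y_1,y_2)$ and $z_0=(z_1,z_2)$, with $y_i,z_i\in\BR^4$, in which $M_sy_0=(\nu_1y_1,\nu_2y_2)$, where $\nu_1\asymp1$ and $0\le\nu_2\le\nu_1$. Define
\[
\phi_1(y;z)=(z_1,\ z_1+\nu_1y_1,\ y_2,\ z_2,\ y',\ z').
\]
On the target of $\phi_1$, let $\phi_2$ be the shear $z_2\mapsto z_2+\nu_2y_2$, and put
\[
D_1=\operatorname{diag}(\rho^{-1/2},\rho^{1/2},1,1,1,1),\qquad D_2=\operatorname{diag}(1,1,\rho^{1/2},1,1,1).
\]
The maps $\phi_1^{\pm1}$ and $\phi_2^{\pm1}$ are bounded. For all $\xi\in W$ we have
\[
|g(0,\rho)\xi|\gg|D_2D_1\phi_1\xi|,\qquad|g(s,\rho)\xi|\gg|D_2\phi_2D_1^{-1}\phi_1\xi|.
\]
Such inequalities pass to exterior powers, on which $\|D_2^{-1}\|\le\rho^{-2}$. Since $D_1$ is self-adjoint, the Cauchy-Schwarz inequality gives
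\[
\|g(0,\rho)\omega\|\,\|g(s,\rho)\omega\|\gg\rho^4\|D_1\phi_1\omega\|\,\|D_1^{-1}\phi_1\omega\|\ge\rho^4\|\phi_1\omega\|^2\gg\rho^4\|\omega\|^2.
\]
If $\tau=0$ then $\nu_2=1$. We may then treat $(y_2,z_2)$ in the same way as $(y_1,z_1)$, and $D_2$ is not needed.
\end{proof}

\begin{lemma}\label{mixed}
For every integer $k\ge1$,
\[
\int_0^1\Big(\int_{[0,1]^2}F((\tau,\beta),2^{-k})\,d\beta\Big)^{1/2}d\tau\ll k^2.
\]
\end{lemma}

\begin{proof}
Let $\rho=2^{-k}$, and let $\delta$ run over the powers of $2$ in $[\rho,1]$. Let $s_\delta=(\tau_\delta,\beta_\delta)$ maximize $F(\cdot,\delta)$ on $[0,1]^3$. If $s\in[0,1]^3$ and $t=|s-s_\delta|\ge\delta$, then Lemma \ref{two points} and \eqref{norm} give
\[
F(s,\delta)^2\le F(s,\delta)F(s_\delta,\delta)\ll(t/\delta)^4F(s,t)^2\ll\delta^{-4}t^{-4}.
\]
For $t<\delta$ we use $F(s,\delta)\ll\delta^{-4}$. In both cases
\begin{equation}\label{decay}
F(s,\delta)\ll\delta^{-2}(\delta+|\tau-\tau_\delta|)^{-2}.
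\end{equation}

Now fix $\tau$, and let $\beta^*$ maximize $F((\tau,\cdot),\rho)$ on $[0,1]^2$. The second part of Lemma \ref{two points} shows that $F(s,\rho)\ll F(s,\delta)$ whenever $s=(\tau,\beta)$ and $\max(\rho,|\beta-\beta^*|)\asymp\delta$. These $\beta$ form a set of area $O(\delta^2)$. Hence \eqref{decay} gives
\[
\int_{[0,1]^2}F((\tau,\beta),\rho)\,d\beta\ll\sum_\delta(\delta+|\tau-\tau_\delta|)^{-2}.
\]
The square root of the last sum is at most $\sum_\delta(\delta+|\tau-\tau_\delta|)^{-1}$. This has $k+1$ terms, each with integral $O(k)$.
\end{proof}

\subsection{Lattices}
We pass from vectors to lattices by weighting subgroups according to their rank, following \cite[\S5]{EMM}.

\begin{proposition}\label{one step}
For every $k\ge1$ there is a function $\hgt_k\asymp_k\hgt$ on lattices $\Lambda\subset W$ such that
\[
\int_0^1\Big(\int_{[0,1]^2}\hgt_k\big(g((\tau,\beta),2^{-k})\Lambda\big)\,d\beta\Big)^{1/2}d\tau\ll k^2\hgt_k(\Lambda)^{1/2}.
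\]
The implied constant in this inequality is independent of $k$ and $\Lambda$.
\end{proposition}

\begin{proof}
Let $\theta\ge2$ bound the norms of $g(s,2^{-k})^{\pm1}$ on $\bigwedge W$ for $s\in[0,1]^3$. For a discrete subgroup $L$ of rank $j$ put
\[
\nu(L)=\theta^{-3j(8d-j)}\covol(L)^{-1},
\]
and let $\hgt_k(\Lambda)=\max_{L\subset\Lambda}\nu(L)$. The maximum is attained at a primitive subgroup. Let $\cF$ be the set of primitive $L\subset\Lambda$ with $\nu(L)\ge\theta^{-2}\hgt_k(\Lambda)$.

We claim that $\cF$ is totally ordered by inclusion. Suppose that $L_1,L_2\in\cF$ have ranks $j_1,j_2$ and that neither contains the other. Then $L_1\cap L_2$ has rank $j<\min(j_1,j_2)$. The standard inequality
\[
\covol(L_1\cap L_2)\covol(L_1+L_2)\le\covol(L_1)\covol(L_2)
\]
(see \cite[Lemma 5.6]{EMM}) gives
\[
\hgt_k(\Lambda)^2\ge\nu(L_1\cap L_2)\nu(L_1+L_2)\ge\theta^{6(j_1-j)(j_2-j)}\nu(L_1)\nu(L_2)\ge\theta^2\hgt_k(\Lambda)^2.
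\]
This is a contradiction. So the claim holds, and $\#\cF\le8d+1$.

Let $g=g(s,2^{-k})$ with $s\in[0,1]^3$. A primitive $L\notin\cF$ satisfies $\nu(gL)<\theta^{-1}\hgt_k(\Lambda)\le\hgt_k(g\Lambda)$. Therefore
\[
\hgt_k(g\Lambda)\le\hgt_k(\Lambda)\sum_{L\in\cF}\|g\omega_L\|^{-1},
\]
where $\omega_L$ is a unit vector in the top exterior power of the span of $L$. Now apply Lemma \ref{mixed} to each term.
\end{proof}

\section{Estimates of \texorpdfstring{$\Sigma(n)$}{Sigma(n)}}\label{sec sum}

This section proves Proposition \ref{exp sum}. By splitting $w$, we may assume that $Q$ has constant sign on $\cC$. We treat the case $Q>0$. For the other case, replace $Q$ by $-Q$ and the map $y\mapsto\bar y$ by $y\mapsto-\bar y$ throughout. This does not change the singular values of $M_s$, so Section \ref{sec height} still applies.

\subsection{Reduction to a theta sum}
By duality it suffices to prove
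\begin{equation}\label{dual}
\sum_nc_n\Sigma(n)\ll\lambda^{1/2+\eps}R^2
\end{equation}
for all sequences with $\sum|c_n|^2=1$ that are supported on $|n_0|\asymp R$, $|n'|\ll1$. Put
\[
r_0=\lambda/R\le\lambda^{-2}.
\]

Let $\varphi$ be a primitive of $(1+u^{-2})^{1/2}$ on $(0,\infty)$. By the Liouville-Green expansion \cite[Ch.~10]{Ol}, the equation $J''+\lambda^2(1+u^{-2})J=0$ has a solution
\[
J(u)=e^{-i\lambda\varphi(u)}\big(\varphi'(u)^{-1/2}+O(\lambda^{-1})\big),
\]
where the error term and each of its derivatives are $O(\lambda^{-1})$ on compact sets. Put $J_n(\tau)=J(4\pi|n_0|\tau/\lambda)$. For $\tau\asymp r_0$ we have $J_n\ll1$ and $J_n'\ll R$.

Let $(R^{-1/2}x_0,x')$ lie in a small neighborhood of $\cC$, and let $n=\nrd x$. For $\kappa_1\in C_c^\infty((t_1,t_2))$ consider
\begin{equation}\label{tau integral}
r_0^{-1}\int\kappa_1(\tau/r_0)J_n(\tau)e(2\tau Q(x_0))\,d\tau.
\end{equation}
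By \eqref{ell}, the phase in the variable $u=4\pi|n_0|\tau/\lambda$ is $\lambda(u\cosh\ell-\varphi(u))$, where $\ell=\ell(x_0)$. Its only critical point is $u=1/\sinh\ell$, which is nondegenerate and corresponds to $\tau\asymp r_0$. The critical value has derivative $\lambda u\sinh\ell=\lambda$ with respect to $\ell$, so it equals $\lambda\ell$ plus a constant. We fix $0<t_1<1<t_2$ and $\kappa_1$ so that $\kappa_1(\tau/r_0)=1$ near all these critical points. By stationary phase, \eqref{tau integral} equals
\[
\lambda^{-1/2}e^{i\lambda\ell(x_0)}\cB_\lambda(R^{-1/2}x_0),
\]
where $|\cB_\lambda|\asymp1$ and all derivatives of $\cB_\lambda$ are bounded.

The function $f=w/\cB_\lambda$ satisfies the same hypotheses as $w$. For $\tau>0$ and $\alpha\in E_\infty$ define
\begin{align*}
\Theta(\tau,\alpha)&=\sum_{x\in1+\cL}f_R(x)\,e\big(\Tr(\alpha\nrd x)+2\tau Q(x_0)\big),\\
V(\tau,\alpha)&=\sum_nc_nJ_n(\tau)\,e(-\Tr(n\alpha)).
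\end{align*}
We substitute \eqref{tau integral} for $e^{i\lambda\ell}$, and detect the equation $\nrd x=n$ by integrating over a bounded fundamental domain $\cD\subset E_\infty$ for the inverse different. Then \eqref{dual} follows from
\begin{equation}\label{goal}
r_0^{-1}\int_{t_1r_0}^{t_2r_0}\int_\cD|V\Theta|\,d\alpha\,d\tau\ll\lambda^\eps R^2.
\end{equation}

Until the last step we regard the bounded variable $\alpha'$ as a parameter, and write $s=(\tau,\alpha_0)\in\BR\times\BC$. Let $\cL^*\supset\cL$ be the dual lattice of $\cL$ under $\langle\cdot,\cdot\rangle$. It is an $\cO$-module. Put
\[
\Lambda(s,r)=g(s,r)\big\{(y_0,y';z_0,z'+\alpha'y'):y\in\cL,\ z\in\cL^*\big\}.
\]

\begin{lemma}\label{weyl}
We have $|\Theta(\tau,\alpha)|^2\ll R^4\hgt(\Lambda(s,1/R))$.
\end{lemma}

\begin{proof}
The bilinear form attached to the phase of $\Theta$ is $\langle x,(M_sy_0,\alpha'y')\rangle$. Hence
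\[
|\Theta|^2\le\sum_{y\in\cL}\Big|\sum_{x\in1+\cL}f_R(x+y)\overline{f_R(x)}\,e\big(\langle x,(M_sy_0,\alpha'y')\rangle\big)\Big|.
\]
The inner sum vanishes unless $R^{-1/2}|y_0|+|y'|\ll1$. By Poisson summation it is
\[
\ll_AR^4\sum_{z\in\cL^*}\big(1+R^{1/2}|z_0+M_sy_0|+|z'+\alpha'y'|\big)^{-A}.
\]
So $|\Theta|^2\ll R^4\sum_{\xi\in\Lambda(s,1/R)}(1+|\xi|)^{-A}$, and we conclude by \eqref{count}.
\end{proof}

\subsection{Energy estimates}
Let $\nabla=(\partial_1,\partial_2)$ be the gradient in $\alpha_0\in\BC$. The equation for $J$ shows that $V$, $\partial_1V$ and $\partial_2V$ are solutions of
\[
V_{\tau\tau}-(\partial_1^2+\partial_2^2)V+\lambda^2\tau^{-2}V=0.
\]
The energy density $\cE[V]=|V_\tau|^2+|\nabla V|^2+\lambda^2\tau^{-2}|V|^2$ satisfies
\[
\partial_\tau\cE[V]=2\operatorname{div}\Re(\overline{V_\tau}\nabla V)-2\lambda^2\tau^{-3}|V|^2.
\]
Let $p(\tau,\alpha_0)\ge0$ be a Lipschitz weight with $|\nabla p|\le-p_\tau$, such that $p$ and $p_\tau$ decay exponentially in $\alpha_0$. Integration by parts gives
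\begin{equation}\label{energy}
\frac{d}{d\tau}\int_\BC p\,\cE[V]\,d\alpha_0\le\int_\BC p_\tau\Big(\big(|V_\tau|-|\nabla V|\big)^2+\lambda^2\tau^{-2}|V|^2\Big)d\alpha_0\le0.
\end{equation}
Define the local energy at scale $r$ by
\[
m(s,r)=r^{-2}\int_\BC\cE[V](\tau,\alpha_0+u)\,e^{-|u|/r}\,du.
\]

\begin{lemma}\label{energy step}
For $\tau>0$, $0\le t\le1$ and $0<\rho\le1/2$ we have, with an absolute implied constant,
\[
\int_{[0,1]^2}m\big(s+r(t,\beta),\rho r\big)\,d\beta\ll m(s,r).
\]
\end{lemma}

\begin{proof}
Since $\int_{[0,1]^2}\rho^{-2}e^{-|u-\beta|/\rho}d\beta\ll e^{-|u|}$, the left side is $\ll m(s+r(t,0),r)$. Apply \eqref{energy} with the weight $(\tau_1,\alpha_1)\mapsto\exp(-(|\alpha_1-\alpha_0|+\tau_1)/r)$. This gives $m(s+r(t,0),r)\le e^tm(s,r)$.
\end{proof}

\subsection{Passing between scales}
We combine the two one-step estimates. Put
\[
G(s,r)=\hgt(\Lambda(s,r))^{1/2}m(s,r)^{1/2}.
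\]

\begin{proposition}\label{scales}
Let $0<r_1\le r_2$, and let $\Omega\subset\BR^3$ be a compact set such that $\Omega-[0,2r_2]^3$ lies in $\{\tau>0\}$. Then
\[
\int_\Omega G(s,r_1)\,ds\ll_\eps(r_2/r_1)^\eps\int_{\Omega-[0,2r_2]^3}G(s,r_2)\,ds.
\]
\end{proposition}

\begin{proof}
Define $G_k$ in the same way as $G$, with $\hgt_k$ in place of $\hgt$. By \eqref{compose} we have $\Lambda(s+rs',2^{-k}r)=g(s',2^{-k})\Lambda(s,r)$. Write $s'=(t,\beta)$ and apply the Cauchy-Schwarz inequality in $\beta$. Lemma \ref{energy step} and Proposition \ref{one step} then give
\[
\int_{[0,1]^3}G_k(s+rs',2^{-k}r)\,ds'\le C_1k^2G_k(s,r),
\]
where $C_1$ depends only on $d$. Integrating over $s\in\Omega-[0,r]^3$, we get
\[
\int_\Omega G_k(s,2^{-k}r)\,ds\le C_1k^2\int_{\Omega-[0,r]^3}G_k(s,r)\,ds.
\]

Fix $k$ so large that $C_1k^2\le2^{k\eps}$, and let $j$ be maximal with $2^{jk}r_1\le r_2$. We apply the last inequality with $r=2^kr_1,\dots,2^{jk}r_1$, enlarging the domain each time. These values of $r$ have sum at most $2r_2$, and the total loss is $(C_1k^2)^j\le(r_2/r_1)^\eps$. Finally $G_k\asymp_kG$, and $G(s,2^{jk}r_1)\ll_kG(s,r_2)$ by \eqref{lipschitz} and the definition of $m$.
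\end{proof}

\subsection{Rational approximation}
Tile the range of $\alpha_0$ by squares of side $r_0$. For a square $\square$ with center $\alpha^\square$, put
\[
\Omega_\square=[t_1r_0,t_2r_0]\times\square,\qquad
\Omega_\square^+=[t_1r_0/2,t_2r_0]\times\{|\alpha_0-\alpha^\square|\le2r_0\}.
\]
For a nonzero pair $(c,a)\in\cO^2$ and real places $v$, define
\[
\|(c,a)\|_0^2=r_0|c_0|^2+r_0^{-1}|c_0\alpha^\square-a_0|^2,\qquad
\|(c,a)\|_v^2=c_v^2+(c_v\alpha_v-a_v)^2.
\]
Minkowski's theorem gives a pair with $\|(c,a)\|_0^2\prod_v\|(c,a)\|_v\ll1$. We multiply it by a nonzero element of $(a\cO+c\cO)^{-1}$ of least absolute norm. This keeps the product bounded, and makes the norm of $a\cO+c\cO$ bounded. We then multiply by a unit so that $\|(c,a)\|_v\asymp1$ at all real places. For each $(\square,\alpha')$ we select the first pair with these three properties in a fixed enumeration of $\cO^2$, and set
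\[
Z=Z(\square,\alpha')=\|(c,a)\|_0^{-2}\gg1.
\]
We have $c\ne0$, since otherwise the product above would be $|\Nm a|/r_0\ge\lambda^2$. Put $\beta=\alpha-a/c$. On $\Omega_\square^+$ we have
\begin{equation}\label{approx}
|c_0|(r_0+|\beta_0|)\asymp(r_0/Z)^{1/2},\qquad|c_v|(1+|\beta_v|)\asymp1\quad(v\text{ real}).
\end{equation}
We call $(\square,\alpha')$ \emph{major} if $Z>\lambda^{1+\eps}$, and \emph{minor} otherwise.

\begin{lemma}\label{Z}
We have $\int\sum_{\square\text{ minor}}r_0^2Z^2\,d\alpha'\ll\log\lambda$.
\end{lemma}

\begin{proof}
Regard $Z$ as a function of $\alpha$, and let $1\le Z_0\le\lambda^{1+\eps}$. If $Z\ge Z_0$, then \eqref{approx} gives $|c_0|\ll(r_0Z_0)^{-1/2}$ and $|c'|\ll1$. This leaves $O((r_0Z_0)^{-1})$ choices of $c$. Moreover $c\alpha$ lies, modulo $\cO$, in a box of volume $O(r_0/Z_0)$. Multiplication by $c$ preserves the Haar measure of $E_\infty/\cO$. So the set where $Z\ge Z_0$ has measure $O(Z_0^{-2})$, and we sum dyadically.
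\end{proof}

\begin{lemma}\label{major}
If $(\square,\alpha')$ is major, then $\Theta$ is negligible on $\Omega_\square$.
\end{lemma}

\begin{proof}
Put $\eta=\lambda^{-\eps/d}$. Multiplying $(c,a)$ by a further unit does not change $\beta$. We may thus arrange that $\|(c,a)\|_v\asymp\eta$ at the real places, and then $\|(c,a)\|_0\ll\eta\lambda^{-1/2}$. Hence
\[
|c_0|(\tau+|\beta_0|)\ll\eta R^{-1/2},\qquad|c_0|\ll\eta\lambda^{-1}R^{1/2},\qquad|c_v|(1+|\beta_v|)\ll\eta.
\]
Write $x=x_1+cu$, where $u\in\cL$ and $x_1$ runs over the $|\Nm c|^4$ classes of $(1+\cL)/c\cL$. The factor $e(\Tr(a\nrd(x)/c))$ depends only on $x_1$. The remaining factor is
\[
\phi(x)=f_R(x)\,e\big(\Tr(\beta\nrd x)+2\tau Q(x_0)\big).
\]
By the bounds above, the derivatives of order $j$ of $u\mapsto\phi(x_1+cu)$ are $O_j(\eta^j)$. The support of this function has volume $O(R^4|\Nm c|^{-4})$. Poisson summation in $u$ therefore gives
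\[
\Theta\ll\Big|\int_{B_\infty}\phi(x)\,dx\Big|+O_j(R^4\eta^j)\qquad(j>4d).
\]

In the integral put $x_0=R^{1/2}\xi$. The phase is a quadratic form in $\xi$ with coefficients $O(R(|\beta_0|+\tau))$, and its gradient has size $\asymp R|\beta_0\xi+\tau\bar\xi|$. The vectors $\xi$ and $\bar\xi$ are linearly independent over $\BC$ on $\cC$, since otherwise $|Q(\xi)|=|\det\xi|$. By compactness the gradient is $\gg R(|\beta_0|+\tau)\gg\lambda$. So the integral is negligible.
\end{proof}

We next bound the height at the scale $r_0/Z$. It can be large only near the light cone $\tau=|\beta_0|$.

\begin{lemma}\label{top height}
Let $r=r_0/Z$. For $s\in\Omega_\square^+$ we have
\[
\hgt(\Lambda(s,r))\ll\Big(1+\frac{r_0}{r+|\tau-|\beta_0||}\Big)^4.
\]
\end{lemma}

\begin{proof}
Let $\eta>0$ be a small constant. By \eqref{count} it suffices to count the pairs $(y,z)\in\cL\times\cL^*$ with
\[
|y_0|\le\eta r^{-1/2},\qquad|z_0+\alpha_0y_0+\tau\bar y_0|\le\eta r^{1/2},\qquad|y'|\le\eta,\qquad|z'+\alpha'y'|\le\eta.
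\]
By \eqref{approx} we have $|c_0|(\tau+|\beta_0|)\asymp r^{1/2}$ and $|c_0|r^{1/2}\ll r/r_0\ll1$. The identity
\[
cz+ay=c(z+\alpha y+\tau\bar y_0)-c\beta y-c\tau\bar y_0
\]
now shows that all components of $cz+ay\in\cL^*$ are $O(\eta)$. For $\eta$ small enough, this forces $cz+ay=0$.

Thus $(y,z)=(cu,-au)$ with $u\in(a\cO+c\cO)^{-1}\cL^*$. The ideal $a\cO+c\cO$ has bounded norm, so $u$ lies in a fixed lattice. We have $z+\alpha y=\beta y$, and the conditions at the real places give $|u'|\ll1$. At the complex place they give $|y_0|\le r^{-1/2}$ and $|\beta_0y_0+\tau\bar y_0|\le r^{1/2}$. So $y_0$ lies in a rectangular box with four sides of each of the lengths
\[
O\Big(\frac{r^{1/2}}{\tau+|\beta_0|}\Big)\qquad\text{and}\qquad O\Big(\frac{r^{1/2}}{r+|\tau-|\beta_0||}\Big).
\]
Dividing by $c_0$, we find that $u_0$ lies in a box with four bounded sides and four sides of length
\[
\ll\frac{\tau+|\beta_0|}{r+|\tau-|\beta_0||}\ll1+\frac{r_0}{r+|\tau-|\beta_0||}.
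\]
The lemma follows by counting the points of a fixed lattice in this box.
\end{proof}

\subsection{Bounds for \texorpdfstring{$\Sigma(n)$}{Sigma(n)}}
Let $(\square,\alpha')$ be minor. Put
\[
r_1=\frac{t_1}{4R},\qquad r_2=\frac{t_1r_0}{4\min(\max(Z,1),\lambda)},\qquad
\Xi(s)=1+\frac{r_0^2}{(r_2+|\tau-|\beta_0||)^2}.
\]
Then $r_1\le r_2\le t_1r_0/4$ and $r_0/Z\ll r_2\ll\lambda^\eps r_0/Z$. Lemma \ref{top height} and \eqref{lipschitz} give
\begin{equation}\label{Xi}
\hgt(\Lambda(s,r_2))^{1/2}\ll\lambda^{4\eps}\Xi(s)\qquad(s\in\Omega_\square^+).
\end{equation}
It remains to see that the energy of $V$ does not concentrate near the light cone. Put
\[
\cE^*=\cE[V]+R^{-2}\cE[\partial_1V]+R^{-2}\cE[\partial_2V],\qquad
m_\square=r_0^{-2}\int_\BC\cE^*(t_1r_0/2,\alpha_0)\,e^{-|\alpha_0-\alpha^\square|/r_0}\,d\alpha_0.
\]

\begin{lemma}\label{flux}
We have $\int_{\Omega_\square^+}\Xi(s)\,ds\ll r_0^3Z$ and $\int_{\Omega_\square^+}\Xi(s)m(s,r_2)\,ds\ll r_0^3Zm_\square$.
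\end{lemma}

\begin{proof}
The first bound follows by integrating in $\tau$ first. For the second, let $p_0=\exp(-(|\alpha_0-\alpha^\square|+\tau)/r_0)$, so that $p_0\asymp1$ on $\Omega_\square^+$. Translating $\alpha_0$ by $u$ changes $p_0\Xi$ by a factor $O((1+|u|/r_2)^2e^{|u|/r_0})$. Since $r_2\le r_0/4$, it follows that
\[
\int_{\Omega_\square^+}\Xi(s)m(s,r_2)\,ds\ll\iint p_0\,\Xi\,\cE[V],
\]
where double integrals are over $[t_1r_0/2,t_2r_0]\times\BC$. Write
\[
\Xi=1+\frac{r_0^2}{r_2}\Psi'(|\beta_0|-\tau),\qquad\Psi(t)=\int_{-\infty}^t\frac{r_2\,du}{(r_2+|u|)^2}\in[0,2].
\]
By \eqref{energy} with $p=p_0$, the term $1$ contributes $O(r_0^3m_\square)$.

For the other term take $p=p_0\Psi(|\beta_0|-\tau)$. Then $-p_\tau=p/r_0+p_0\Psi'\ge|\nabla p|$, so we may integrate \eqref{energy} in $\tau$ to get
\[
\iint p_0\Psi'\Big(\big(|V_\tau|-|\nabla V|\big)^2+\lambda^2\tau^{-2}|V|^2\Big)\ll r_0^2m_\square.
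\]
The same bound holds with $R^{-1}\partial_jV$ in place of $V$. Since $\lambda/\tau\asymp R$, it gives $\iint p_0\Psi'|\nabla V|^2\ll r_0^2m_\square$. Combining the two bounds, we obtain $\iint p_0\Psi'\cE[V]\ll r_0^2m_\square$. The lemma follows because $r_0/r_2\ll Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exp sum}]
We must prove \eqref{goal}. Since $V\ll R$, the major pairs $(\square,\alpha')$ contribute negligibly by Lemma \ref{major}.

Let $(\square,\alpha')$ be minor, and let $\Omega$ be obtained from $\Omega_\square$ by thickening $\square$ by $r_1$. By \eqref{lipschitz}, the height of $\Lambda(s,1/R)$ changes by a bounded factor when $\alpha_0$ moves by at most $r_1$, or when $1/R$ is replaced by $r_1$. As $|V|^2\ll R^{-2}\cE[V]$, the mean of $|V|$ over the disc of radius $r_1$ about $\alpha_0$ is $\ll R^{-1}m(s,r_1)^{1/2}$. Lemma \ref{weyl} therefore gives
\[
\int_{\Omega_\square}|V\Theta|\,ds\ll R\int_\Omega G(s,r_1)\,ds.
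\]
We have $\Omega-[0,2r_2]^3\subset\Omega_\square^+$ and $r_2/r_1\le\lambda$. We apply in turn Proposition \ref{scales}, the bound \eqref{Xi}, the Cauchy-Schwarz inequality and Lemma \ref{flux}. This yields
\[
\int_{\Omega_\square}|V\Theta|\,ds\ll\lambda^{5\eps}R\int_{\Omega_\square^+}\Xi(s)m(s,r_2)^{1/2}\,ds\ll\lambda^{5\eps}R\,r_0^3Zm_\square^{1/2}.
\]
So the minor pairs contribute to the left side of \eqref{goal} at most a constant times
\[
\lambda^{5\eps}R\Big(\int\sum_{\square\text{ minor}}r_0^2Z^2\,d\alpha'\Big)^{1/2}\Big(\int\sum_\square r_0^2m_\square\,d\alpha'\Big)^{1/2}.
\]
The first integral is $O(\log\lambda)$ by Lemma \ref{Z}. For the second, note that $\sum_\square e^{-|\alpha_0-\alpha^\square|/r_0}\ll e^{-|\alpha_0|}$. By periodicity and Parseval's identity, the second integral is
\[
\ll\int_\cD\cE^*(t_1r_0/2,\alpha)\,d\alpha\ll R^2\sum_n|c_n|^2=R^2.
\]
This proves \eqref{goal} after renaming $\eps$.
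\end{proof}

\section{Lower bounds}\label{sec lower}

\begin{proof}[Proof of Proposition \ref{sharp}]
By \eqref{kuznecov} there is a constant $A$ such that $\sum_{|\lambda_j-\lambda|\le A}|P_Y(\psi_j,1)|^2\ge1$ for large $\lambda$. Both claims follow once we show that only $O(\lambda)$ terms of this sum are nonzero. The spaces $L^2(\widetilde X)_\pi$ have bounded dimension, since the level is fixed. By Section \ref{sec reps}, it therefore suffices to show that only $O(\lambda)$ representations $\pi$ in the window lie in the class of a form $\psi$ with $P_Y(\psi,1)\ne0$.

By strong approximation, $P_Y(\psi,1)$ is a constant times the integral of $\psi$ over $D^1\backslash D^1(\BA_\BQ)$. For almost all primes $p=v\bar v$ that split in $E$, the group $D^1(\BQ_p)$ is the diagonal of $\SL(2,\BQ_p)^2$. So the translates of $\psi$ by $(g,1)$ and by $(1,g^{-1})$ have the same period, and hence $P_Y(T_v\psi,1)=P_Y(T_{\bar v}\psi,1)$. As the period is nonzero, $T_v$ and $T_{\bar v}$ have the same eigenvalue on $\psi$. Thus $\pi$ and its Galois conjugate $\pi^\sigma$ have the same adjoint lift at almost all split places. At almost all inert places this is automatic. As in Section \ref{sec reps}, we get $\pi^\sigma\simeq\pi\otimes\chi$ with $\chi$ in a fixed finite set.

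Suppose that $\pi$ is dihedral. It is then induced from one of finitely many quadratic extensions of $E$, by a character of bounded conductor with infinity type $(|z|^{i\lambda_\pi},|z|^{-i\lambda_\pi})$. Such an extension has a unit of infinite order, which confines $\lambda_\pi$ to a fixed arithmetic progression. So the window contains $O(1)$ dihedral representations.

If $\pi$ is not dihedral, a theorem of Lapid and Rogawski \cite{LR} states that the relation $\pi^\sigma\simeq\pi\otimes\chi$ makes $\pi$ a twist of a base change from $\BQ$. Hence $\chi=\mu/\mu^\sigma$ for a unitary Hecke character $\mu$, and we fix one such $\mu$ for each $\chi$. Now $\pi\otimes\mu$ is Galois invariant, so by \cite{La} it is the base change of a cuspidal representation of $\GL(2)$ over $\BQ$. The central character of this representation lies in a fixed finite set. It corresponds to a Maass cusp form of weight $0$ or $1$, of bounded level, and with spectral parameter $\lambda_\pi/2$. By the Selberg trace formula there are $O(\lambda)$ such forms with $|\lambda_\pi-\lambda|\le A$.
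\end{proof}

\end{document}
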